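\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\htop}{\mathrm{h}_{top}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Cyl}{\operatorname{Cyl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\title{Entropy and homology on aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

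\begin{abstract}
In 1977, Katok conjectured that on a closed manifold covered by Euclidean space, the topological entropy of every continuous map is at least the logarithm of the spectral radius of its action on homology. We disprove this conjecture in every dimension $n\geq5$, and its version for aspherical manifolds already in dimension four. Our maps are piecewise linear, expand second homology exponentially, and send every orbit to one of finitely many fixed points.\par
We also show that asphericity does not help in any class of differentiability: a $C^r$ counterexample to Shub's entropy conjecture on an arbitrary closed manifold produces one on a manifold covered by Euclidean space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

This paper concerns the topological entropy that a homotopy class forces on its members. On surfaces the answer comes from semiconjugacies. A homeomorphism of $\T^2$ homotopic to a linear Anosov map has that map as a factor \cite{Fra}. A homeomorphism isotopic to a pseudo-Anosov map has at least as much entropy \cite{FS}, and one of its subsystems factors onto the pseudo-Anosov map \cite{Han85}. Even the case of equality is well understood. Handel \cite{Han88} showed that the semiconjugacy is then defined on the whole surface. Carrasco, F.~Rodriguez Hertz, J.~Rodriguez Hertz and Ures \cite{CRRU} recently proved that, for $C^\infty$ diffeomorphisms, it has cellular fibers and is a metric isomorphism over the measure of maximal entropy.

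The lower bounds on which this theory rests make no use of derivatives. They are obtained by following orbits in a contractible universal cover, and it is natural to ask whether such a cover forces entropy in higher dimensions too. For a self-map $F$ of a closed manifold $M$, the bound one expects is
\begin{equation}\label{eq:shub}
\htop(F)\geq\log\spr(F_*),
\end{equation}
where $\spr(F_*)$ is the spectral radius of $F_*$ on $H_*(M;\R)$. Shub \cite{Shu} conjectured \eqref{eq:shub} for $C^1$ maps, and Yomdin \cite{Yom} proved it for $C^\infty$ maps. For continuous maps, Manning \cite{Man} proved the part of \eqref{eq:shub} that comes from $H_1$. In higher degrees it fails, as shown by Shub's map of $S^2$ \cite{Shu} and by Pugh's homeomorphism \cite{Pug}. In both examples the growing class is carried by a simply connected suspension, which cannot happen on an aspherical manifold. In 1977, Katok \cite{Kat} proposed the following statement.
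\begin{center}
\begin{minipage}[t]{.8\textwidth}
\textbf{Katok's conjecture.} If the universal cover of a closed manifold $M$ is homeomorphic to $\R^n$, then \eqref{eq:shub} holds for every continuous map $F:M\to M$.
\end{minipage}
\end{center}
\medskip
It has been proved for tori \cite{MiP}, for infra-nilmanifolds \cite{MaP}, and for infra-solvmanifolds of type (R) \cite{FL}. To our knowledge it has remained open in general. We show that it is false.

Call a map \emph{terminating} if it has finitely many fixed points and every orbit reaches one of them after finitely many iterates. A terminating continuous map of a compact metric space has zero entropy.

\begin{maintheorem}\label{mainthm:katok}
For every $n\geq4$ there exist a closed smooth aspherical $n$-manifold $M$ and a terminating continuous map $F:M\to M$ such that $(1+\sqrt5)/2$ is an eigenvalue of $F_*$ on $H_2(M;\R)$. In particular,
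\[
\htop(F)=0<\log\spr(F_*).
\]
If $n\geq5$, the universal cover of $M$ is diffeomorphic to $\R^n$. The map $F$ is piecewise linear for a smooth triangulation of $M$, and hence Lipschitz.
\end{maintheorem}

\subsection{Prescribing the action on homology}
Theorem \ref{mainthm:katok} comes from a general construction. It transfers the homological action of any homotopy equivalence to an aspherical space, one degree higher, and leaves the entropy behind. Polyhedra are always compact, and PL stands for piecewise linear.

\begin{maintheorem}\label{mainthm:realization}
Let $g$ be a self-homotopy equivalence of a connected polyhedron $Y$. Then there exist an aspherical polyhedron $X$ with $\dim X\leq\dim Y+1$ and a terminating PL homotopy equivalence $f:X\to X$ with the following property. For every $k\geq0$ and every $\lambda\neq1$, the generalized $\lambda$-eigenspace of $f_*$ on $H_{k+1}(X;\C)$ is isomorphic to that of $g_*$ on $H_k(Y;\C)$.
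\end{maintheorem}

\begin{corollary}\label{cor:units}
For every $k\geq2$ and every algebraic unit $\lambda\neq1$, there is a closed manifold $M$ covered by Euclidean space and a continuous map of $M$ with zero entropy having $\lambda$ as an eigenvalue on $H_k(M;\C)$.
\end{corollary}

Thus Manning's theorem extends to no degree $k\geq2$, even on these manifolds.

\subsection{Differentiable maps}
The same construction can be made to respect differentiability.

\begin{maintheorem}\label{mainthm:smooth}
Let $r\geq1$. If \eqref{eq:shub} fails for a $C^r$ self-map of some closed manifold, then it fails for a $C^r$ self-map of a closed manifold whose universal cover is diffeomorphic to Euclidean space.
\end{maintheorem}

A recent preprint \cite{OAI} constructs a $C^1$ self-map of a closed manifold with zero entropy and with eigenvalue $2$ on second homology. Together with that result, Theorem \ref{mainthm:smooth} shows that Katok's conjecture fails even for $C^1$ maps. None of our proofs uses \cite{OAI}.

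\begin{remark}[What is not proved]
The maps in Theorems \ref{mainthm:katok} and \ref{mainthm:smooth} have degree zero. Theorem \ref{mainthm:realization} gives homotopy equivalences, but only of polyhedra. We do not know whether \eqref{eq:shub} holds for homeomorphisms of closed aspherical manifolds, and we do not decide Katok's conjecture for manifolds covered by $\R^3$ or $\R^4$.
\end{remark}

\subsection{Outline of the proof}
\begin{enumerate}
\item Attaching a cone $CY$ to a space contributes the homology of $Y$, shifted up by one degree. If a map acts on the cone by $g$ while pushing points away from the apex, the attachment adds a single fixed point and no entropy, however complicated $g$ is. We need an aspherical space that is built from finitely many such cones, compatibly with a self-map. See Section \ref{sec:cones}.
\item We find it as an infinite cyclic cover, with the deck transformation as the self-map. Let $L$ be a flag triangulation of the mapping torus of $g$, and $\overline L$ its infinite cyclic cover. We build a compact space $Z$ from a union of tori, indexed by the simplices of $L$, and the mapping cylinder of $L\to S^1$. One infinite cyclic cover of $Z$ is the classifying space of the right-angled Artin group of $\overline L$, so $Z$ is aspherical. A second infinite cyclic cover unwinds a circle in each of the tori as well. It is built from finitely many cells, on which the deck transformation acts trivially, and one cone on $Y$, on which it acts by $g$. This proves Theorem \ref{mainthm:realization}. The reflection trick of Davis then gives Theorem \ref{mainthm:katok}. See Section \ref{sec:aspherical}.
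\item For Theorem \ref{mainthm:smooth} we change the radial motion in the cones so that the map is differentiable along its chain recurrent set. It can then be smoothed elsewhere without adding entropy. See Section \ref{sec:smoothing}.
\end{enumerate}

\subsection{Relation with semiconjugacies and Nielsen theory}
The known cases of Katok's conjecture compare a map with a linear model, for instance by counting Nielsen classes, whose growth bounds the entropy from below \cite{Iva}. Our examples show where this breaks down. For the map $F$ of Theorem \ref{mainthm:katok}, all iterates have the same finite set of fixed points, while their Lefschetz numbers grow exponentially. So on an aspherical manifold, homological growth can be concentrated in the index of a single fixed point. No subsystem of $F$ has a factor of positive entropy, and hence no model in the style of Franks or Handel can account for this growth.

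By Yomdin's theorem, every $C^\infty$ map homotopic to $F$ has entropy at least $\log\frac{1+\sqrt5}2$. The least entropy in this homotopy class therefore depends on the regularity. In a pseudo-Anosov class, by contrast, homeomorphisms and $C^\infty$ diffeomorphisms have the same least entropy \cite{FS,GK}.

\subsection{Relation with constructions of aspherical spaces}
Collapsing the dynamics at the apex of a cone is the device of Shub and Pugh. The idea of replacing a complex by an aspherical one with the same homology is due to Kan and Thurston \cite{KT}. The difficulty here is to keep a finite complex, a self-map and control of the entropy all at once. We use the observation behind the work of Bestvina and Brady \cite{BB}: a right-angled Artin group, seen through the homomorphism sending each generator to $1$, behaves like the suspension of its defining complex. The fundamental group of our $X$ is the kernel of a homomorphism $A_{\overline L}\rtimes\Z\to\Z$, where $A_{\overline L}$ is the Artin group of $\overline L$. Infinite covers of flag complexes were used in Bestvina--Brady theory by Leary \cite{Lea}. The round cells of Section \ref{sec:cones} are the cores of Asimov's round handles \cite{Asi}.

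\section{Preliminaries}\label{sec:preliminaries}

All maps are continuous. Spaces have the homotopy type of CW complexes, and all pairs are cofibered. A space is \emph{aspherical} if it is connected and its universal cover is contractible. We write $S^1=\R/\Z$. Points of the cone $CY$ are written $ty$, with $t\in[0,1]$ and $y\in Y$, and the apex is denoted by $c$. The cone on the empty set is a point.

\subsection{Recurrence and retractions}
Let $f$ be a self-map of a compact metric space, and let $\cR(f)$ be its chain recurrent set. We use the following standard facts. The set $\cR(f)$ is compact, $f(\cR(f))=\cR(f)$, and the restriction of $f$ to $\cR(f)$ is chain recurrent. Every neighborhood of $\cR(f)$ contains $\cR(f')$ for all $f'$ sufficiently $C^0$-close to $f$. Every invariant measure is supported on $\cR(f)$, so this set carries all the entropy.

If $f$ is terminating, Poincar\'e recurrence shows that its invariant measures are supported on its fixed points. The variational principle then gives $\htop(f)=0$.

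\begin{lemma}\label{lem:retract}
Let $\iota:X\to M$ and $\kappa:M\to X$ be maps of compact metric spaces with $\kappa\iota=\Id$. For $f:X\to X$, set $F=\iota f\kappa$. Then $\htop(F)=\htop(f)$ and $\cR(F)=\iota(\cR(f))$. If $f$ is terminating, so is $F$. Every eigenvalue of $f_*$ on $H_k(X;\C)$ is an eigenvalue of $F_*$ on $H_k(M;\C)$.
\end{lemma}

\begin{proof}
We have $F(M)\subset\iota(X)$ and $F\iota=\iota f$, and both $\iota$ and $\iota_*$ are injective.
\end{proof}

\subsection{Flag complexes}
A simplicial complex is \emph{flag} if every finite set of pairwise adjacent vertices spans a simplex. Barycentric subdivisions are flag, and so are covering spaces of flag complexes.

Let $K$ be a locally finite simplicial complex and $(\Omega,0)$ a pointed graph. We denote by $\Omega^K$ the set of families $w=(w_v)$ of points of $\Omega$, indexed by the vertices of $K$, such that $\{v:w_v\neq0\}$ is empty or spans a simplex. It is the union of the products $\Omega^\sigma$ over the simplices $\sigma$ of $K$, and is a CW complex. Pointed maps and pointed homotopies of $\Omega$ act on $\Omega^K$ coordinate by coordinate.

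\begin{theorem}[See \cite{CD}]\label{thm:salvetti}
If $K$ is flag, then $(S^1)^K$ is aspherical.
\end{theorem}

This is the Salvetti complex of the right-angled Artin group of $K$. The theorem is usually stated for finite $K$. The general case follows by exhausting $K$ by finite full subcomplexes.

\subsection{Closed aspherical manifolds}

\begin{theorem}[Davis {\cite[\S\S15, 17]{Dav83}}, {\cite[Chapter 11]{Dav08}}]\label{thm:davis}
Let $V$ be a compact aspherical manifold with boundary, either PL or smooth. Then $V$ embeds as a retract in a closed aspherical manifold of the same dimension and category.
\end{theorem}

\begin{theorem}[Stallings \cite{Sta}]\label{thm:stallings}
Let $M$ be a closed smooth aspherical manifold of positive dimension. If $j\geq1$ and $\dim M+j\geq5$, then the universal cover of $M\times\T^j$ is diffeomorphic to Euclidean space.
\end{theorem}

\begin{lemma}\label{lem:manifold}
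Every aspherical polyhedron $X$ is a retract of a closed smooth aspherical manifold $M$. If $\dim X\leq2$, one can take $\dim M=4$, with the inclusion and the retraction PL for a smooth triangulation of $M$.
\end{lemma}

\begin{proof}
For the first statement, apply Theorem \ref{thm:davis} to a smooth regular neighborhood of $X$ in some Euclidean space.

Suppose that $\dim X\leq2$. A simplexwise linear map $X\to\R^4$ in general position is injective except for finitely many transverse double points, interior to $2$-simplices. Near each of them, choose complex coordinates in which the two sheets are the axes, and blow up the origin. This separates the sheets, so $X$ embeds in a PL $4$-manifold. Apply Theorem \ref{thm:davis} to a regular neighborhood of $X$ there. The retraction onto $X$ can be approximated by a PL retraction, and every PL $4$-manifold has a compatible smooth structure.
\end{proof}

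\section{Attaching cones}\label{sec:cones}

\subsection{Models}

\begin{definition}
Let $\beta$ be a self-map of a space $B$. A \emph{model} of $(B,\beta)$ is a polyhedron $X$ with a self-map $f$ for which there is a homotopy equivalence $e:X\to B$ with $ef\simeq\beta e$.
\end{definition}

Fix a continuous nondecreasing function $\varphi:[0,\frac12]\to[0,1]$ with $\varphi(0)=0$ and $\varphi(\frac12)=1$. It will govern the radial motion in our cones. Until Section \ref{sec:smoothing} we only need $\varphi(t)=2t$.

\begin{lemma}[Cone lemma]\label{lem:cone}
Let $\alpha$ and $\beta$ be self-maps of $A$ and $B$, and let $\psi:A\to B$ satisfy $\psi\alpha=\beta\psi$. Let $\beta'$ be the induced self-map of the mapping cone $B'=B\cup_\psi CA$. Suppose that $(X,f)$ is a model of $(B,\beta)$ and that $(Y,g)$ is a model of $(A,\alpha)$. Then $(B',\beta')$ has a model $(X',f')$ such that:
\begin{enumerate}
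\item $X'=N\cup_YCY$, where $N$ is a polyhedron containing $X$ and $Y$ as disjoint subpolyhedra, and $\dim X'\leq\max\{\dim X,\dim Y+1\}$;
\item $f'=f\varrho$ on $N$, for a retraction $\varrho:N\to X$;
\item $f'(ty)=\varphi(t)g(y)$ for $t\leq\frac12$, and $f'(ty)\in N$ for $t\geq\frac12$.
\end{enumerate}
If $f$ and $g$ are PL and $\varphi(t)=2t$, then $f'$ can be taken PL.
\end{lemma}

\begin{proof}
Replacing $B$ by the mapping cylinder of $\psi$, we may assume that $A\subset B$, that $\alpha=\beta|_A$, and that $B'=B\cup CA$. Let $e_X:X\to B$ and $e_Y:Y\to A$ be the homotopy equivalences given by the models.

Choose a simplicial map $j$ from a subdivision of $Y$ to $X$ with $e_Xj\simeq e_Y$ in $B$. Let $N$ be its simplicial mapping cylinder \cite[\S2.C]{Hat}. Then (1) holds, and there is a PL retraction $\varrho:N\to X$ that is a homotopy equivalence and satisfies $\varrho|_Y\simeq j$. By homotopy extension, $e_X\varrho$ is homotopic to a map $e:N\to B$ with $e|_Y=e_Y$. Since $e$ and $e_Y$ are homotopy equivalences, $e:(N,Y)\to(B,A)$ is a homotopy equivalence of pairs.

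Hence there is a map $u:(N,Y)\to(N,Y)$ with $eu\simeq\beta e$ as maps of pairs. Its restriction to $Y$ is homotopic to $g$, so by homotopy extension we may assume that $u|_Y=g$. Then $(X',u\cup Cg)$ is a model of $(B',\beta')$.

As maps from $N$ to $B$,
\[
eu\simeq\beta e_X\varrho\simeq e_Xf\varrho\simeq ef\varrho .
\]
So there is a homotopy $u_s:N\to N$ from $u_0=u$ to $u_1=f\varrho$. Define $f'=u_1$ on $N$, and
\[
f'(ty)=\begin{cases}\varphi(t)g(y),&0\leq t\leq\frac12,\\ u_{2t-1}(y),&\frac12\leq t\leq1.\end{cases}
\]
This map is continuous because $u_0|_Y=g$, and it satisfies (2) and (3). Replace $u_s$ by $u_{\theta s}$ in its definition and let $\theta$ go from $1$ to $0$. This deforms $f'$ to a map that equals $u$ on $N$ and differs from $Cg$ only by a reparametrization of the radius. Thus $f'\simeq u\cup Cg$.

Finally, suppose that $f$ and $g$ are PL and $\varphi(t)=2t$. Then $f'$ is PL on $N$. On $\{t\leq\frac12\}$ it is a dilation followed by the cone on $g$, so it is PL there as well. On the collar $\{\frac12\leq t\leq1\}$, replace $f'$ by a PL map into $N$ that is homotopic to it relative to the two ends.
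\end{proof}

\begin{corollary}\label{cor:terminating}
If $\varphi(t)=2t$ and $f$ is terminating, then $f'$ is terminating.
\end{corollary}

\begin{proof}
The apex is fixed. For any other point of the cone, the radius doubles until it is at least $\frac12$. The orbit then enters $N$, and one step later it enters $X$, where $f'=f$.
\end{proof}

Note that nothing is required here of the dynamics of $g$.

\subsection{Round cones}
Given a map $\chi:Z\to S^1$, let
\[
\overline Z=\{(z,s)\in Z\times\R:\chi(z)=s\bmod1\},\qquad \tau(z,s)=(z,s-1),
\]
be the corresponding infinite cyclic cover and its deck transformation. Up to isomorphism, $(\overline Z,\tau)$ depends only on the homotopy class of $\chi$.

The \emph{round cone} of a map $p:K\to S^1$ is its mapping cylinder $\Cyl(p)$. It contains a copy of $K$, along which it will be attached, and a copy of $S^1$, its \emph{core}. When $p$ is the projection $S^1\times S^{k-1}\to S^1$, the round cone is $S^1\times D^k$, and we call it a \emph{round $k$-cell}.

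\begin{lemma}\label{lem:round}
Let $Z'=Z\cup_\psi\Cyl(p)$, where $\psi:K\to Z$, and let $\chi:Z'\to S^1$ have degree one on the core. Let $\overline K$ be the cover of $K$ defined by $p$. Then $\psi$ has a $\tau$-equivariant lift $\overline\psi:\overline K\to\overline Z$, and there is a $\tau$-equivariant map from $\overline{Z'}$ to the mapping cone of $\overline\psi$ that is a homotopy equivalence.
\end{lemma}

\begin{proof}
On $\Cyl(p)$, the map $\chi$ is homotopic to the projection onto the core. In particular $\chi\psi\simeq p$, which gives the lift. The preimage of the core is a $\tau$-invariant line, and $\overline{Z'}$ is obtained from $\overline Z$ by attaching along $\overline\psi$ the mapping cylinder of a map from $\overline K$ to this line. Collapse the line to a point.
\end{proof}

We will apply Lemma \ref{lem:round} to two kinds of round cones. For a round $k$-cell, $(S^{k-1},\Id)$ is a model of $(\overline K,\tau)$. The second kind is given by the next lemma.

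\begin{lemma}\label{lem:torus}
Let $g$ be a self-homotopy equivalence of a connected polyhedron $Y$. There exist a finite connected flag complex $L$ with $\dim L\leq\dim Y+1$ and a map $p:L\to S^1$ such that $(Y,g)$ is a model of $(\overline L,\tau)$.
\end{lemma}

\begin{proof}
We may assume that $g$ is cellular. Let $T=Y\times[0,1]/(y,1)\sim(g(y),0)$ be the mapping torus, with its projection to $S^1$. Its cover $\overline T$ is a bi-infinite telescope of mapping cylinders of $g$. Let $i_m:Y\to\overline T$ be the inclusion at height $m\in\Z$. Since $g$ is a homotopy equivalence, so is $i_0$, and $\tau i_0=i_{-1}\simeq i_0g$. Thus $(Y,g)$ is a model of $(\overline T,\tau)$.

The finite CW complex $T$ is homotopy equivalent to a finite simplicial complex of the same dimension \cite[Theorem 2C.5]{Hat}. Let $L$ be the barycentric subdivision of that complex, and let $p$ be the composition $L\to T\to S^1$.
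\end{proof}

\section{An aspherical space made of round cones}\label{sec:aspherical}

Fix $Y$ and $g$ as in Theorem \ref{mainthm:realization}, and let $L$ and $p$ be given by Lemma \ref{lem:torus}.

\subsection{The space $Z$}
Let $O$ be a copy of $\R/\Z$, and let $\Omega=[0,1]\cup O$ be the graph obtained by gluing $1\in[0,1]$ to the origin of $O$. Its base point is the free end $0$ of the interval. For a locally finite simplicial complex $K$, set
\[
E_K=\{w\in\Omega^K:w_v\in O\text{ for some }v\},\qquad
P_K=\{w\in\Omega^K:w_v\in[0,1]\text{ for all }v\}.
\]
Then $\Omega^K=E_K\cup P_K$, and $E_K\cap P_K=\{w\in P_K:\max_vw_v=1\}$. We identify this intersection with $K$ by taking the numbers $w_v/\sum_uw_u$ as barycentric coordinates. The set $P_K$ is the cone on it, with apex the point all of whose coordinates are $0$. Therefore
\begin{equation}\label{eq:decomposition}
\Omega^K=E_K\cup_KCK .
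\end{equation}

There are two natural maps on $E_K$. Collapsing $O$ to the point $1$ in every coordinate gives a retraction
\[
q:E_K\to K .
\]
Collapsing $[0,1]$ to the origin of $O$ in every coordinate, and adding the resulting angles, gives a map
\[
a:E_K\to S^1,
\]
which vanishes on $K$. Observe that a point of $E_K$ amounts to a point $x\in K$ together with one angle for each vertex at which the barycentric coordinate of $x$ is maximal. The map $q$ forgets the angles.

Write $E=E_L$. We replace the cone in \eqref{eq:decomposition} by a round cone, and define
\[
Z=E\cup_L\Cyl(p).
\]
Let $\xi:Z\to S^1$ be equal to $pq$ on $E$ and to the projection onto the core on $\Cyl(p)$. Extend $a$ to $Z$ by zero, and set
\[
\chi=\xi+a:Z\to S^1 .
\]
The cover defined by $\xi$ will show that $Z$ is aspherical. The cover defined by $\chi$ will carry the dynamics.

\subsection{Asphericity}

\begin{proposition}\label{prop:aspherical}
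The space $Z$ is aspherical.
\end{proposition}

\begin{proof}
Consider the infinite cyclic cover of $Z$ defined by $\xi$. Its part over $E$ is the pullback of $\overline L\to L$ by $q$. Give $\overline L$ the lifted triangulation. By the description of the points of $E_K$ above, this pullback is $E_{\overline L}$. By Lemma \ref{lem:round} and \eqref{eq:decomposition}, the whole cover is homotopy equivalent to
\[
E_{\overline L}\cup_{\overline L}C\overline L=\Omega^{\overline L}.
\]
The collapse $\Omega\to O$ is a pointed homotopy equivalence, so $\Omega^{\overline L}\simeq(S^1)^{\overline L}$. Since $\overline L$ is flag, this space is aspherical by Theorem \ref{thm:salvetti}. Hence $Z$ is aspherical.
\end{proof}

\subsection{Decomposition into round cells}

\begin{proposition}\label{prop:cells}
The space $E$ is obtained from the empty set by attaching finitely many round $k$-cells, with $k\leq\dim L$, and $\chi$ has degree one on each of their cores.
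\end{proposition}

\begin{proof}
Each coordinate of a point of $E$ lies in exactly one of the sets $\{0\}$, $(0,1)$ and $O$. So $E$ is the disjoint union of the pieces
\[
O^\sigma\times(0,1)^\eta,
\]
where $\sigma$ and $\eta$ are disjoint sets of vertices, $\sigma\neq\varnothing$, the set $\sigma\cup\eta$ spans a simplex of $L$, and the remaining coordinates are $0$. The closure of such a piece is $O^\sigma\times[0,1]^\eta$. If a coordinate $w_v$ with $v\in\eta$ equals $0$, then $v$ drops out of $\eta$. If it equals $1$, then $v$ passes from $\eta$ to $\sigma$. In both cases $\eta$ becomes smaller. Hence $E$ is built by attaching the sets $O^\sigma\times[0,1]^\eta$ along $O^\sigma\times\partial([0,1]^\eta)$, in order of increasing $\#\eta$.

For each piece, choose $v\in\sigma$ and give the torus $O^{\sigma\setminus\{v\}}$ its product cell structure. Attaching the piece amounts to attaching, in order of increasing dimension, the round cells
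\[
O^{\{v\}}\times e\times[0,1]^\eta,\qquad e\text{ a cell of }O^{\sigma\setminus\{v\}} .
\]
These are round $k$-cells with $k\leq\#\sigma-1+\#\eta\leq\dim L$. Along the core of such a cell only the angle $w_v$ varies. There $q$ is constant and $a$ has degree one, so $\chi=pq+a$ has degree one.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm:realization}}
Let $\overline Z$ and $\overline E$ be the covers defined by $\chi$. Since $\chi$ has degree one on the core of $\Cyl(p)$, the space $\overline Z$ is connected. It is aspherical by Proposition \ref{prop:aspherical}.

We may assume that $g$ is PL. Take $\varphi(t)=2t$. We start from the empty set and go through the round cells of Proposition \ref{prop:cells}. At each step we apply Lemma \ref{lem:round}, and then Lemma \ref{lem:cone} with the model $(S^{k-1},\Id)$. By Corollary \ref{cor:terminating}, this produces a terminating PL model of $(\overline E,\tau)$, of dimension at most $\dim L$. At each step the relative homology has rank one and $\tau$ acts trivially on it. Thus $H_*(\overline E;\C)$ is finite dimensional, and the only eigenvalue of $\tau_*$ on it is $1$.

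Now attach $\Cyl(p)$, and apply the same two lemmas with the model $(Y,g)$ of $(\overline L,\tau)$. We obtain a terminating PL model $(X,f)$ of $(\overline Z,\tau)$, with $\dim X\leq\dim Y+1$. The polyhedron $X$ is aspherical because $\overline Z$ is, and $f$ is a homotopy equivalence because $\tau$ is a homeomorphism.

Finally, Lemma \ref{lem:round} gives isomorphisms
\[
H_{k+1}(\overline Z,\overline E;\C)\cong\widetilde H_k(\overline L;\C)\cong\widetilde H_k(Y;\C)
\]
that carry $\tau_*$ to $g_*$. For $\lambda\neq1$, pass to generalized $\lambda$-eigenspaces in the exact sequence of the pair $(\overline Z,\overline E)$. The terms coming from $\overline E$ vanish, and the last assertion of the theorem follows. \qed

\subsection{Proof of Theorem \ref{mainthm:katok} and Corollary \ref{cor:units}}
Let $Y$ be a wedge of two circles, and let $g$ induce the automorphism $x\mapsto xy$, $y\mapsto x$ of its fundamental group. The eigenvalues of $g_*$ on $H_1(Y)$ are $(1\pm\sqrt5)/2$. Theorem \ref{mainthm:realization} gives an aspherical polyhedron $X$ of dimension two and a terminating PL map $f$ with the same eigenvalues on $H_2(X)$.

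By Lemma \ref{lem:manifold}, $X$ is a PL retract of a closed smooth aspherical $4$-manifold $M_0$, and hence of $M=M_0\times\T^{n-4}$. Lemma \ref{lem:retract} gives the map $F$. For $n\geq5$, the universal cover of $M$ is diffeomorphic to $\R^n$ by Theorem \ref{thm:stallings}. This proves Theorem \ref{mainthm:katok}.

For Corollary \ref{cor:units}, write $\lambda$ as an eigenvalue of a matrix in $GL_d(\Z)$. Every such matrix is induced by a self-homotopy equivalence of a wedge $Y$ of $d$ spheres of dimension $k-1$. Apply Theorem \ref{mainthm:realization}, Lemmas \ref{lem:manifold} and \ref{lem:retract}, and Theorem \ref{thm:stallings} as above. \qed

\section{A criterion for smoothing}\label{sec:smoothing}

Fix $r\geq1$. In this section the components of a manifold may have different dimensions.

\begin{definition}\label{def:along}
A self-map $f$ of a polyhedron $X$ is \emph{$C^r$ along its recurrent set} if there are an open neighborhood $U$ of $\cR(f)$ and a subspace $W\subset X$, with the structure of a smooth manifold, such that $f(U)\subset W$ and $f:U\cap W\to W$ is $C^r$.
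\end{definition}

In this situation $\cR(f)=f(\cR(f))\subset W$.

\begin{proposition}[Smoothing criterion]\label{prop:smoothing}
Let $f$ be a self-map of an aspherical polyhedron $X$ that is $C^r$ along its recurrent set. Then there are a closed manifold $M$, whose universal cover is diffeomorphic to Euclidean space, and a $C^r$ map $F':M\to M$ with
\[
\htop(F')\leq\htop(f)\qquad\text{and}\qquad\spr(F'_*)\geq\spr(f_*).
\]
\end{proposition}

\begin{proof}
Shrinking $W$ and $U$, we may assume that $W$ is the interior of a compact smooth manifold with boundary $W_0\subset X$.

We first embed $X$ in a manifold, smoothly on $W_0$. By Lemma \ref{lem:manifold}, $X$ is a retract of a closed smooth aspherical manifold $M_0$. By smooth approximation and homotopy extension, the inclusion is homotopic to a map $\iota_0:X\to M_0$ that is smooth on $W_0$. Let $\iota_1$ be a continuous extension to $X$ of a smooth embedding of $W_0$ in a Euclidean space. Let $e$ be any embedding of $X$ in a Euclidean space, and set
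\[
\iota_2(x)=\operatorname{dist}(x,W_0)\cdot(1,e(x)).
\]
The map $(\iota_1,\iota_2)$ is injective, and is a smooth embedding on $W_0$. Its image is bounded, so we may regard it as lying in a torus $\T^j$, with $j\geq5$. Put $M=M_0\times\T^j$ and $\iota=(\iota_0,\iota_1,\iota_2)$. By Theorem \ref{thm:stallings}, $M$ is covered by Euclidean space.

The embedding $\iota$ has a left homotopy inverse. By Borsuk's homotopy extension theorem, it has a left inverse $\kappa:M\to X$. We identify $X$ with $\iota(X)$ and set $F=\iota f\kappa$. By Lemma \ref{lem:retract}, $\cR(F)=\cR(f)$. This set has an open neighborhood $V\subset\kappa^{-1}(U)$ in $M$ such that $V\cap W$ is a closed submanifold of $V$. Moreover $F(V)\subset W$, and $F$ is $C^r$ on $V\cap W$.

Let $V'\subset V$ be a compact neighborhood of $\cR(F)$. By the relative Whitney approximation theorem, $F:V\to W$ can be approximated by $C^r$ maps into $W$ that agree with $F$ on $V\cap W$. Patch such a map, outside $V'$, with a smooth approximation of $F$. This gives $C^r$ maps $F':M\to M$, arbitrarily $C^0$-close to $F$, with
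\[
F'(V')\subset W\qquad\text{and}\qquad F'=F\text{ on }V'\cap W .
\]
If $F'$ is close enough to $F$, then it is homotopic to $F$ and $\cR(F')\subset V'$. Hence $\cR(F')=F'(\cR(F'))\subset V'\cap W$, so $F'=F$ on $\cR(F')$. It follows that $\htop(F')\leq\htop(F)$, and Lemma \ref{lem:retract} completes the proof.
\end{proof}

\subsection{Differentiable cones}
From now on, let $\varphi$ be smooth, vanish near $0$, and have exactly one fixed point $t_0$ in $(0,\frac12)$.

\begin{lemma}\label{lem:smoothcone}
In Lemma \ref{lem:cone}, suppose that $f$ and $g$ are $C^r$ along their recurrent sets. Then so is $f'$, and $\htop(f')=\max\{\htop(f),\htop(g)\}$.
\end{lemma}

\begin{proof}
Define $\ell:X'\to[0,1]$ by $\ell(ty)=t$ and $\ell|_N=1$. Extend $\varphi$ by the value $1$ on $[\frac12,1]$. Then $\ell f'=\varphi\ell$. Since $\varphi$ is nondecreasing, its chain recurrent set is its set of fixed points $\{0,t_0,1\}$. Thus $\cR(f')$ lies in the union of the three disjoint compact invariant sets $\{c\}$, $t_0Y$ and $N$. On $t_0Y$ the map is a copy of $g$, and on $N$ it is $f\varrho$. By Lemma \ref{lem:retract},
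\[
\cR(f')=\{c\}\cup t_0\cR(g)\cup\cR(f),
\]
which gives the formula for the entropy.

Let $(U_f,W_f)$ and $(U_g,W_g)$ be as in Definition \ref{def:along}. Choose small open intervals $I'\subset I$ around $t_0$ with $\varphi(I')\subset I$, and a small $\delta>0$ with $\varphi(\delta)=0$. Set
\[
W=\{c\}\sqcup I\cdot W_g\sqcup W_f,\qquad
U=\{\ell<\delta\}\sqcup I'\cdot U_g\sqcup\bigl(\varrho^{-1}(U_f)\setminus Y\bigr).
\]
Then $U$ is an open neighborhood of $\cR(f')$ and $f'(U)\subset W$. On the three parts of $U\cap W$, the map $f'$ is constant, equal to $\varphi\times g$, and equal to $f$, respectively.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm:smooth}}
Let $G$ be a $C^r$ self-map of a closed manifold $S$ for which \eqref{eq:shub} fails. Replacing $G$ by an iterate, we may assume that
\begin{equation}\label{eq:gap}
\log\spr(G_*)>\htop(G)+2\log2 .
\end{equation}
The map $G$ need not be a homotopy equivalence, so we first build one out of it.

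Let $Y$ be the polyhedron obtained from $\{1,2\}\times S\times[0,1]^2$ by collapsing the boundary to a point $*$. It has a cell structure with one vertex and no edges, so it is simply connected. Choose two disjoint squares $D,D'$ in the interior of $[0,1]^2$, and homotheties $h:D\to[0,1]^2$ and $h':D'\to[0,1]^2$. Define $g:Y\to Y$ by
\begin{align*}
g(1,x,u)&=(1,G(x),h(u))&&\text{for }u\in D,\\
g(1,x,u)&=(2,x,h'(u))&&\text{for }u\in D',\\
g(2,x,u)&=(1,x,h(u))&&\text{for }u\in D,
\end{align*}
and send all other points to $*$. On $\widetilde H_{k+2}(Y;\Z)=H_k(S;\Z)\oplus H_k(S;\Z)$ it acts by
\[
\begin{pmatrix}G_*&I\\ I&0\end{pmatrix}.
\]
This operator is invertible, so $g$ is a homotopy equivalence. If $\lambda$ is an eigenvalue of $G_*$, both roots of $\mu^2-\lambda\mu-1$ are eigenvalues of $g_*$, and their sum is $\lambda$. Hence $g_*$ has an eigenvalue of modulus at least $\frac12\spr(G_*)>1$.

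The map $g$ is constant near $*$. So the set $\Lambda$ of points whose orbits never reach $*$ is compact, and $\cR(g)\subset\{*\}\cup\Lambda$. Near $\Lambda$, the space $Y$ is a manifold and $g$ is $C^r$. Therefore $g$ is $C^r$ along its recurrent set.

Recording the first coordinate along orbits maps $\Lambda$ onto a subshift of $\{1,2\}^{\mathbb N}$. This itinerary determines the coordinate $u$. Over each itinerary, the coordinate $x$ follows an orbit of $G$ with pauses. Thus an $(m,\varepsilon)$-spanning set for $G$ is $(m,\varepsilon)$-spanning for each fiber, and Bowen's inequality \cite[Theorem 17]{Bow} gives
\[
\htop(g)\leq\log2+\htop(G).
\]

Now repeat the proof of Theorem \ref{mainthm:realization} for this pair $(Y,g)$, without making $g$ piecewise linear. Use the new function $\varphi$, and Lemma \ref{lem:smoothcone} in place of Corollary \ref{cor:terminating}. The models $(S^{k-1},\Id)$ are smooth and have zero entropy. We obtain an aspherical polyhedron $X$ and a map $f$, which is $C^r$ along its recurrent set, with
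\[
\htop(f)\leq\htop(G)+\log2\qquad\text{and}\qquad\log\spr(f_*)\geq\log\spr(G_*)-\log2 .
\]
By \eqref{eq:gap}, $\htop(f)<\log\spr(f_*)$. Proposition \ref{prop:smoothing} finishes the proof. \qed

\end{document}
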